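\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{propo}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\e}{\varepsilon}
\newcommand{\RR}{\mathbb R}
\newcommand{\HH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\hex}{h_{\rm ex}}
\newcommand{\err}{\mathrm{err}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}

\title[Stable solutions with many vortices]{On the second variations of Ginzburg--Landau energies with many vortices and applications to mean-field limits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We answer a question of Sandier and Serfaty on the consequences of stability for mean-field limits of the two-dimensional Ginzburg--Landau equations with magnetic field. Consider solutions of bounded Morse index whose energy and applied field grow at most like a small power of $1/\e$. We prove that the limiting vorticity is a bounded nonnegative function. It equals the induced field on the critical set of that field and vanishes elsewhere. This rules out vortex sheets, which occur for critical points and which second inner variations alone do not exclude. In a convex sample, the limit solves an obstacle problem. These results come from a bound on the number of pairs of vortices of a stable solution that is valid at every distance. When the applied field is of order $|\log\e|$ and the energy is $O(|\log\e|^2)$, the interior vortices of a stable solution have positive degrees and are separated at the optimal scale.
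\end{abstract}

\maketitle

\section{Introduction and statement of the main results}

We study how stability of Ginzburg--Landau solutions passes to the limit when the number of vortices tends to infinity. Our main results are Theorems \ref{thm-MF}, \ref{thm-pair}, \ref{thm-micro} and \ref{thm-convex}.

Let $\Omega\subset\RR^2$ be smooth, bounded and simply connected. The energy of a superconductor in an applied field $\hex\geq0$ is
$$\mathcal G_\e(u,A)=\frac12\int_\Omega\Big(|\nabla_Au|^2+(\curl A-\hex)^2+\frac{(1-|u|^2)^2}{2\e^2}\Big),$$
where $u:\Omega\to\mathbb C$, $A:\Omega\to\RR^2$ and $\nabla_A=\nabla-iA$. With $h=\curl A$ and $j=\operatorname{Re}(\overline{iu}\,\nabla_Au)$, its critical points solve
\begin{equation}\label{GL}
-\nabla_A^2u=\e^{-2}u(1-|u|^2),\qquad -\nabla^\perp h=j\quad\text{in }\Omega,
\end{equation}
together with $h=\hex$ and $n\cdot\nabla_Au=0$ on $\partial\Omega$. They are smooth in a suitable gauge and satisfy $|u|\leq1$; see \cite[Chapter 3]{SS}.

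A solution is {\it stable} in an open set $U$ if the second variation of $\mathcal G_\e$ is nonnegative on smooth variations compactly supported in $U$. Its {\it Morse index} is the largest dimension of a space of such variations, with $U=\Omega$, on which the second variation is negative definite.

\medskip\noindent
{\bf Notation.} We write $\nabla^\perp=(-\partial_2,\partial_1)$, and $n$ is the outer normal. We denote by $F_\e(u,A;U)$ the integral defining $\mathcal G_\e$, taken over $U$ and with $\hex=0$. For compactly supported variations, $F_\e$ and $\mathcal G_\e$ differ by a constant. Our local results also cover the model without magnetic field, in which $A=0$, only $u$ is varied, and only the first equation in \eqref{GL} is imposed. We set $\sigma=1$ for the full model and $\sigma=0$ for this one. The {\it vorticity} is
$$\mu(u,A)=\curl j+\sigma\curl A .$$
Finally, $B_t$ stands for the disc of radius $tR$ about a fixed center, where $0<R\leq 1$ is fixed.

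\subsection{Second inner variations and limiting vorticities}
For a bounded number of vortices and no magnetic field, Serfaty \cite{Se} proved that stable solutions converge to stable critical points of the renormalized energy. In higher dimensions, Le \cite{Le} computed the limit of the second inner variations along a smooth filament. He found the second variation of area plus a discrepancy, which vanishes for fields that are holomorphic in the normal directions, and deduced that the filament is stable. Later work in codimension two includes \cite{MK,Ba,BGH}. In all these limits the multiplicity of the vortices stays bounded.

Above the first critical field, however, a superconductor contains an unbounded number of vortices. Sandier and Serfaty \cite{SS03}, \cite[Chapter 13]{SS} showed that the normalized vorticities of critical points converge to a measure $\mu=-\Delta h+h$ satisfying a weak form of $\mu\nabla h=0$. This condition allows $\mu$ to change sign and to concentrate on curves. Solutions with such {\it vortex sheets} were constructed by Aydi \cite{Ay}, and the possible limits were studied by Le \cite{Le09} and Rodiac \cite{Ro19}. Among the open problems in \cite[Chapter 15]{SS} is to find what stability adds to this picture.

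The closest earlier work is that of Rodiac \cite{Ro}. Assuming convergence of the energies, he passed to the limit in the second inner variation. The resulting inequality does not exclude sheets. It is satisfied by a measure carried by a segment in a small square and, when $\sigma=0$, by every critical measure. Our first theorem shows that stability itself does exclude them. No convergence of energies is assumed.

\begin{theorem}\label{thm-MF}
There is a universal $\alpha>0$ with the following property. Let $(u_\e,A_\e)$, $\e\to0$, be critical points of $\mathcal G_\e$ with uniformly bounded Morse index. Suppose that
\begin{equation}\label{hyp}
\mathcal G_\e(u_\e,A_\e)+\hex^2\leq CN_\e^2,\qquad N_\e\to\infty,\qquad N_\e\leq\e^{-\alpha}.
\end{equation}
Pass to a subsequence along which $\hex/N_\e\to\lambda$ and $\curl A_\e/N_\e\rightharpoonup h$ in $H^1(\Omega)$, so that $\mu(u_\e,A_\e)/N_\e\rightharpoonup\mu=-\Delta h+h$ in $H^{-1}(\Omega)$. Then $h\in W^{2,p}(\Omega)$ for all $p<\infty$, and
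\begin{equation}\label{limit}
-\Delta h+h=\mu=h\,\mathbf 1_{\{\nabla h=0\}}\ \text{ in }\Omega,\qquad h=\lambda\ \text{ on }\partial\Omega .
\end{equation}
In particular $0\leq\mu\leq\lambda$.
\end{theorem}

The standard case is $N_\e=\hex$, of order $|\log\e|$ or larger. One consequence is that solutions satisfying \eqref{hyp} and forming a vortex sheet must have unbounded index.

\subsection{The vortices of a stable solution}
Theorem \ref{thm-MF} rests on the following interior estimate at fixed $\e$.

\begin{theorem}\label{thm-pair}
There are universal $\alpha_0,\gamma>0$, and constants $C,\e_0>0$ depending only on $R$, such that the following holds for $\sigma\in\{0,1\}$ and $\e<\e_0$. Let $(u,A)$ be a stable solution in $B_8$ with $|u|\leq1$ and $F:=F_\e(u,A;B_8)\leq\e^{-2\alpha_0}$. Then there are distinct points $a_k\in B_2$ and nonzero integers $d_k$ such that
\begin{gather}
\Big|\int f\,\mu(u,A)-2\pi\sum_kd_kf(a_k)\Big|\leq\e^\gamma\|f\|_{C^1}\quad\text{for all }f\in C^1_c(B_2),\label{jac}\\
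\sum_kd_k^2\leq \frac{CF}{|\log\e|},\label{deg}\\
P(\ell):=\sum_{0<|a_k-a_l|\leq\ell}|d_k||d_l|\leq C\ell^2F\quad\text{for all }\ell>0 .\label{pair}
\end{gather}
If $\sigma=0$, then moreover $|a_k-a_l|\geq1/C$ for $k\neq l$.
\end{theorem}

The main assertion is \eqref{pair}. It says that close pairs are, up to a constant, no more frequent than for $\sqrt F$ uniformly distributed points. In particular $\sum|d_k|\leq C\sqrt F$.

\begin{remark}
When $\sigma=0$, the number of vortices in $B_2$ is bounded independently of the energy, and each has degree $o(\sqrt F)$. Hence, for stable solutions without magnetic field with $|u|\le 1$ and energy at most $N_\e^2\leq\e^{-2\alpha_0}$, the vorticity divided by $N_\e$ tends to zero in the interior.
\end{remark}

\begin{theorem}\label{thm-micro}
In the setting of Theorem \ref{thm-MF}, suppose that $\lambda>0$ and that the solutions are stable in a disc $B_8\subset\Omega$. Then
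$$\frac{2\pi}{N_\e}\sum_k|d_k|\delta_{a_k}\rightharpoonup\mu\quad\text{in }B_1,$$
so no vorticity is lost by cancellation. Suppose in addition that $\log N_\e=o(|\log\e|^{1/2})$. Then for small $\e$ the vortices in $B_1$ all have positive degree, and their mutual distances are at least $c\,\hex^{-1/2}$, with $c>0$ independent of $\e$.
\end{theorem}

The scale $\hex^{-1/2}$ cannot be improved when there are of order $\hex$ vortices.

Here is the reason behind these results. Formally, vortices interact through the fundamental solution $\Gamma$ of $-\Delta+\sigma$. Because $\Delta\Gamma=\sigma\Gamma$ away from the origin, the block of the Hessian belonging to the $k$-th vortex has trace of order $d_kh(a_k)$, where $h$ is the field not produced by that vortex. The block coupling two vortices has size $|d_kd_l|/|a_k-a_l|^2$. In a nonnegative matrix the off-diagonal blocks are controlled by the diagonal ones, so vortices cannot crowd. This is a quantitative version of Earnshaw's theorem, whose qualitative version is used in \cite{Se}.

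An inner variation does not see this Hessian, because it drags the surrounding current along with the vortices, at a large cost. We therefore combine two variations. The first is an inner variation that translates each small cluster of vortices rigidly, as in \cite{BBH,SS}. It produces no discrepancy term in the cores, about which we need no information. The second is an outer variation of the potential, which returns the current to equilibrium.

\subsection{Convex samples}
Caffarelli and Salazar \cite{CaS} proved that in a convex planar domain the equation \eqref{limit} has only one patch of zero gradient. Theorem \ref{thm-MF} makes this fact applicable to stable solutions.

\begin{theorem}\label{thm-convex}
In the setting of Theorem \ref{thm-MF}, let $\Omega$ be convex and $\lambda>0$. Put $m=\min h$. Then $\mu=m\mathbf 1_{\{h=m\}}$, and $h$ is the unique minimizer of $\int_\Omega(|\nabla f|^2+f^2)$ among functions $f\geq m$ with $f=\lambda$ on $\partial\Omega$.
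\end{theorem}

So in a convex sample the macroscopic limits of all metastable states lie in a one-parameter family of obstacle problems. In the opposite direction, local minimizers with a large prescribed number of vortices were constructed by Contreras and Serfaty \cite{CoS} and by Contreras and Jerrard \cite{CJ}.

\subsection{Further questions}
Three problems are not settled here.

{\bf 1. The cores.} We do not prove that $|d_k|=1$. This would require information at the scale $\e$.

{\bf 2. Larger fields.} Does Theorem \ref{thm-MF} hold whenever $N_\e\ll\e^{-1}$?

{\bf 3. Higher dimensions.} Our argument is planar. It does not address the question of Pigati and Stern \cite{PS} on integrality of the limit varifolds of stable solutions.

\medskip
Section \ref{sec-rel} compares the variations of the Ginzburg--Landau energy with those of the London energy. Theorem \ref{thm-pair} is proved in Section \ref{sec-pair}, Theorems \ref{thm-MF} and \ref{thm-micro} in Section \ref{sec-MF}, and Theorem \ref{thm-convex} in Section \ref{sec-convex}.

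\section{A relation between Ginzburg--Landau and London variations}\label{sec-rel}

In this section and the next, $(u,A)$ is as in Theorem \ref{thm-pair}, and $\mu=\mu(u,A)$. If $\sigma=0$ then $\dv j=0$, and we let $h$ be the function with mean zero on $B_8$ such that $j=-\nabla^\perp h$. In both cases
$$\mu=-\Delta h+\sigma h,\qquad\|h\|_{H^1(B_8)}^2\leq CF .$$
Where $\rho:=|u|>0$, write locally $u=\rho e^{i\theta}$ and $v=\nabla\theta-A=j/\rho^2$. There we have $\curl v+\sigma h=0$, and
\begin{equation}\label{polar}
\dv(\rho^{-2}\nabla h)=\sigma h,\qquad\Delta\rho+\e^{-2}\rho(1-\rho^2)=\rho|v|^2 .
\end{equation}

We use the following form of Meyers' theorem \cite{Me}. There is a universal $p\in(2,4]$ such that, if $\dv(a\nabla f)=g$ with $1\leq a\leq4$ in a disc of radius $2t\leq1$, then the $L^p$ norm of $\nabla f$ on the concentric disc of radius $t$ is at most $Ct^{-1}(\|\nabla f\|_{L^2}+\|g\|_{L^2})$. Set
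$$r=\e^{\frac{p-2}{20p}},\qquad s=r^{1/4},\qquad M=\e^{-\alpha_0}.$$
The symbol $M^*$ denotes a quantity $CM^b$, where the exponent $b$ is universal and independent of $\alpha_0$. We write $\err$ for any quantity of size at most $M^*r^{1/4}$, and call it {\it negligible}. Only finitely many exponents $b$ occur. We fix $\alpha_0$ so small that $M$ and every $M^*$ are at most $r^{-1/20}$ for small $\e$. Then $|\err|\leq\e^\gamma$ for a universal $\gamma>0$.

\subsection{Clusters}
Rescale a disc of radius $2\e$ to unit size and use the Coulomb gauge. The rescaled potential has $H^1$ norm at most $C\e M\leq1$, and $|u|\leq1$. Interior estimates therefore give $|\nabla\rho|\leq C/\e$ in $B_{15/2}$ and slightly beyond. So a point where $\rho<1/2$ carries a fixed amount of potential energy within distance $\e/2$. Choosing a maximal $\e$-separated set of such points, we obtain at most $CM^2$ points $x_i$ with
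$$\{\rho<1/2\}\cap B_{15/2}\subset\bigcup_iB(x_i,\e).$$
Put $\mathcal O=B_7\setminus\bigcup_iB(x_i,r)$.

\begin{lemma}\label{lem-amp}
We have $\displaystyle\mathcal R:=\int_{\mathcal O}\Big(|\nabla\rho|^2+\frac{(1-\rho^2)^2}{\e^2}+(1-\rho^2)|v|^2\Big)\leq Cr^{30}$.
\end{lemma}

\begin{proof}
On the $r/2$-neighborhood of $\mathcal O$ we have $\rho\geq1/2$. Let $\mathcal O'$ be the $r/4$-neighborhood. Meyers' theorem, applied to \eqref{polar} on a covering with bounded overlap, gives $\|v\|_{L^p(\mathcal O')}\leq CM/r$. Let $q=p/(p-2)\geq2$. Since $0\leq1-\rho^2\leq1$, we have $\int(1-\rho^2)^q\leq4\e^2M^2$. By H\"older's inequality and $\e^{2/q}=r^{40}$,
$$\int_{\mathcal O'}(1-\rho^2)|v|^2\leq C(\e M)^{2/q}M^2r^{-2}\leq Cr^{30}.$$
Multiply the second equation in \eqref{polar} by $\xi^2(1-\rho)$, where $\xi\in C_c^\infty(\mathcal O')$ equals $1$ on $\mathcal O$ and $|\nabla\xi|\leq C/r$. Integrating by parts bounds the other two terms of $\mathcal R$ by $C\int_{\mathcal O'}(1-\rho^2)|v|^2+C\e^2M^2r^{-2}$.
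\end{proof}

We call the components of $\bigcup_iB(x_i,4r)$ {\it cells}, and those of $\bigcup_iB(x_i,2s)$ {\it groups}. A {\it cluster} is a cell or a group. We put $\delta_T=r$ if $T$ is a cell and $\delta_T=s$ if $T$ is a group. Two points of a cluster $T$ can be joined inside $T$ by a path of length at most $M^*\delta_T$. A group lies at distance at least $s$ from every cell that it does not contain.

Fix a smooth $0\leq\zeta\leq1$, supported in $\bigcup_iB(x_i,2r)$, equal to $1$ on $\bigcup_iB(x_i,3r/2)$, and with $|\nabla\zeta|\leq C/r$. For a cluster $T\subset B_7$, choose a point $a_T\in T$ and set
$$\mu_T=\zeta\mu\mathbf 1_T,\qquad d(T)=-\frac1{2\pi}\int_T\nabla^\perp\zeta\cdot\nabla\theta .$$
The function $\mu_T$ is smooth. By the coarea formula, $d(T)$ is an integer, namely the degree of $u$ around $T$. Finally, let $H$ solve
$$-\Delta H+\sigma H=\zeta\mu\ \text{ in }B_7,\qquad H=h\ \text{ on }\partial B_7 .$$

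\begin{lemma}\label{lem-cl}
We have $\|(1-\zeta)\mu\|_{H^{-1}(B_7)}+\|H-h\|_{H^1(B_7)}\leq Cr^{14}$. For each cluster $T\subset B_7$, we have $|d(T)|+\|\mu_T\|_{H^{-1}(\RR^2)}\leq M^*$ and
\begin{equation}\label{point}
\Big|\int f\mu_T-2\pi d(T)f(a_T)\Big|\leq M^*\delta_T\|f\|_{C^1(T)} .
\end{equation}
\end{lemma}

\begin{proof}
In $\mathcal O$ we have $\mu=\curl(j-v)$, and $\|j-v\|_{L^2(\mathcal O)}^2\leq\mathcal R$. This gives the first assertion.

It suffices to prove the rest for a cell, and then to sum over the cells of a group. Since $\mu=\curl(j+A)$ and $j+A=\nabla\theta+(j-v)$ on $\supp\nabla\zeta$, we have $|\int\mu_T-2\pi d(T)|\leq Cr^{14}$. Also
\begin{equation}\label{weak}
\int f\mu_T=\int_T\big(\nabla h\cdot\nabla(\zeta f)+\sigma h\zeta f\big),\qquad|T|\leq CM^2r^2 .
\end{equation}
Taking $f=1$ bounds $d(T)$. Applying \eqref{weak} to $f-f(a_T)$ gives \eqref{point}. H\"older's and Sobolev's inequalities, with an exponent $p'$ so large that $r^{-2/p'}\leq M$, give $\|f\|_{L^2(T)}\leq M^*r\|f\|_{H^1}$. With \eqref{weak}, this bounds the $H^{-1}$ norm.
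\end{proof}

\subsection{Translating the clusters}
Recall that $\Gamma$ is the fundamental solution of $-\Delta+\sigma$. Thus $\Gamma=\frac1{2\pi}K_0(|x|)$ if $\sigma=1$, and $\Gamma=-\frac1{2\pi}\log|x|$ if $\sigma=0$.

\begin{propo}\label{prop-rel}
Consider a family of disjoint clusters $T\subset B_4$ and vectors $e_T$ with $|e_T|\leq1$. Put $\dot\mu=-\sum_T\partial_{e_T}\mu_T$. Then
\begin{gather}
\sum_T\int\partial_{e_T}H\,\mu_T=\err,\label{first}\\
\sum_T\int\partial^2_{e_T}H\,\mu_T+\int(\Gamma*\dot\mu)\,\dot\mu+C\Big(\sum_T|d(T)||e_T|\Big)^2\geq\err .\label{second}
\end{gather}
\end{propo}

\begin{proof}
{\it Step 1: The deformation.} Choose a smooth field $X$, supported in the cells of the given clusters, with $X=e_T$ on $B(x_i,3r)$ for $x_i\in T$, and with $|\nabla^kX|\leq Cr^{-k}$ for $k\le 2$. Then $\supp\nabla X$ lies in $\mathcal O$, at distance at least $r$ from $\supp\zeta$. Put $\Phi_t(x)=x+tX(x)$.

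Let $Y$ be a smooth $1$-form with compact support in $B_7$, to be chosen in Step 3. If $\sigma=1$, set
$$u_t=u\circ\Phi_t^{-1},\qquad A_t=(\Phi_t)_*(A+tY).$$
If $\sigma=0$, we require $Y=\nabla\varphi$ with $\varphi\in C_c^\infty(B_7)$, and set $u_t=(e^{-it\varphi}u)\circ\Phi_t^{-1}$ and $A_t=0$. Let $F(t)=F_\e(u_t,A_t;B_7)$. At a critical point, the second derivative of the energy along a path is the second variation in the direction of its velocity; compare \cite[Proposition 2.1]{Le}. Hence $F'(0)=0$ and $F''(0)\geq0$.

Let $J_t=\det\nabla\Phi_t$ and $g_t=J_t(\nabla\Phi_t)^{-1}(\nabla\Phi_t)^{-T}$. For $f\in H^1(B_7)$, define the London energy along the deformation by
$$L(f;t)=\frac12\int_{B_7}\Big(g_t(\nabla^\perp f+tY,\nabla^\perp f+tY)+\sigma J_t^{-1}(f+t\curl Y)^2\Big).$$
Let $S_{ab}=\operatorname{Re}\big(\overline{(\nabla_Au)_a}(\nabla_Au)_b\big)$. A change of variables gives
$$F(t)-L(h;t)=\frac12\int_{B_7}\Big(g_t:(S-j\otimes j)+t^2(\rho^2-1)g_t(Y,Y)+J_t\frac{(1-\rho^2)^2}{2\e^2}\Big).$$
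Outside $\supp\nabla X$, we have $g_t=I$ and $J_t=1$. In $\mathcal O$, we have
$$S-j\otimes j=\nabla\rho\otimes\nabla\rho+\rho^2(1-\rho^2)v\otimes v.$$
The middle term of the integrand is nonpositive. By Lemma \ref{lem-amp},
\begin{equation}\label{Lh}
|L'(h;0)|\leq Cr^{29},\qquad L''(h;0)\geq-Cr^{28}.
\end{equation}

{\it Step 2: The variations of $L(H;\cdot)$.} Define
$$j_t=(\Phi_t)_*(-\nabla^\perp H-tY),\qquad H_t\,dx=(\Phi_t)_*\big((H+t\curl Y)\,dx\big).$$
Then $L(H;t)=\frac12\int(|j_t|^2+\sigma H_t^2)$. Moreover $\mu_t:=\curl j_t+\sigma H_t$ is the push-forward of $\zeta\mu\,dx$ by $\Phi_t$. Its derivative at $t=0$ is therefore $\dot\mu$, and
$$\int H\mu_t=\int H(x+tX)\,\zeta\mu.$$
For compactly supported $\mathfrak j$ we have $\int j_0\cdot\mathfrak j=\int H\curl\mathfrak j$. Using dots for derivatives at $t=0$, we conclude that
\begin{equation}\label{LH}
L'(H;0)=\sum_T\int\partial_{e_T}H\,\mu_T,\qquad
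L''(H;0)=\int\big(|\dot{j}|^2+\sigma\dot H^2\big)+\sum_T\int\partial_{e_T}^2H\,\mu_T .
\end{equation}

{\it Step 3: The choice of $Y$.} We have $\dot{j}=-\mathcal L_Xj_0-Y$, where $\mathcal L_X$ is the Lie derivative. So we may prescribe $\dot{j}$ to be any smooth form with compact support in $B_7$. When $\sigma=0$, the requirement on $Y$ amounts to $\curl\dot{j}=\dot\mu$.

Let $\psi=\Gamma*\dot\mu$, so that
$$\int_{\RR^2}(|\nabla\psi|^2+\sigma\psi^2)=\int\psi\dot\mu.$$
By \eqref{point}, on $B_6\setminus B_5$ we have
\begin{equation}\label{far}
|\psi|+|\nabla\psi|\leq C\sum_T|d(T)||e_T|+\err .
\end{equation}
Let $\chi\in C_c^\infty(B_6)$ satisfy $0\leq\chi\leq1$ and $\chi=1$ near $\overline{B_5}$.

If $\sigma=1$, take $\dot{j}=-\chi\nabla^\perp\psi$. Then $\dot H=\dot\mu-\curl\dot{j}=\chi\psi+\nabla\chi\cdot\nabla\psi$.

If $\sigma=0$, then $\int\dot\mu=0$ shows that $-\nabla^\perp\psi=\nabla\psi^*$ outside $\overline{B_4}$, with $\psi^*$ single valued. Normalize $\psi^*$ to have mean zero on $B_6\setminus B_5$. Take $\dot{j}=-\nabla^\perp\psi$ in $B_5$ and $\dot{j}=\nabla(\chi\psi^*)$ outside $B_5$.

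In both cases, \eqref{far} gives
\begin{equation}\label{cut}
\int\big(|\dot{j}|^2+\sigma\dot H^2\big)\leq\int\psi\dot\mu+C\Big(\sum_T|d(T)||e_T|\Big)^2+\err .
\end{equation}

{\it Step 4: Replacing $h$ by $H$.} The function $H$ solves $\Delta H=\sigma H$ within distance $r$ of $\supp\nabla X$. Hence $|\nabla^kH|\leq M^*r^{-1-k}$ on $\supp\nabla X$ for $k\leq3$. On the same set, \eqref{weak} gives $|\nabla^k\psi|\leq M^*r^{-3-k}$ for $k\leq2$. It follows that $|Y|+|\curl Y|\leq M^*r^{-5}$ there.

The terms of $L''(f;0)$ that depend on $f$ are all supported in $\supp\nabla X$. They are either quadratic in $(f,\nabla f)$ with coefficients $O(r^{-2})$, or bilinear in $(f,\nabla f)$ and $(Y,\curl Y)$ with coefficients $O(r^{-1})$. By Lemma \ref{lem-cl},
$$|L''(H;0)-L''(h;0)|\leq M^*r^{14}r^{-6}.$$
The same bound holds for the first derivatives, for which we may take $Y=0$. Now \eqref{first} and \eqref{second} follow from \eqref{Lh}, \eqref{LH} and \eqref{cut}.
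\end{proof}

\section{Pairs of vortices}\label{sec-pair}

In this section we prove Theorem \ref{thm-pair}. For a cluster $T$, let $\epsilon_T$ be the sign of $d(T)$, with $\epsilon_T=1$ if $d(T)=0$. For a family $\cS$ of disjoint clusters in $B_4$, put
$$m(\cS)=\sum_{T\in\cS}|d(T)|,\qquad\tilde\mu_\cS=\sum_{T\in\cS}\epsilon_T\mu_T,$$
and
$$\HH(\cS)=\sigma\sum_{T\in\cS}\int H\mu_T-\sigma\int(\Gamma*\tilde\mu_\cS)\,\tilde\mu_\cS+C_0\,m(\cS)^2 .$$
Here $C_0$ is four times the constant in \eqref{second}. The middle term is nonpositive, since $\Gamma$ is a positive definite kernel when $\sigma=1$.

\begin{lemma}\label{lem-two}
{\rm(i)} We have $\HH(\cS)\geq\err$.

{\rm(ii)} Let $\cS,\cS'$ be two such families, $e$ a unit vector and $\ell>0$. Suppose that for all $T\in\cS$ and $T'\in\cS'$ the vector $z=a_{T'}-a_T$ satisfies $\ell/4\leq|z|\leq2\ell$ and makes an angle at most $\pi/8$ with $e$. Suppose also that either all the clusters are cells and $\ell\geq s$, or all are groups and $\ell^{-1}\leq M^*$. Then for $0\leq\tau\leq1$,
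\begin{equation}\label{two}
\tau\,\frac{m(\cS)\,m(\cS')}{\ell^2}\leq C\big(\HH(\cS)+\tau^2\HH(\cS')\big)+\err .
\end{equation}
\end{lemma}

\begin{proof}
We apply \eqref{second} twice and add the results. The first time, $e_T=\epsilon_Te$ on $\cS$ and $e_T=\tau\epsilon_Te$ on $\cS'$. The second time, $e_T=\epsilon_Te^\perp$ on $\cS$ and $e_T=-\tau\epsilon_Te^\perp$ on $\cS'$.

Apart from the term with $C$, the terms involving only $\cS$ add up to
$$\sum_{T\in\cS}\int\Delta H\,\mu_T-\int\Delta(\Gamma*\tilde\mu_\cS)\,\tilde\mu_\cS .$$
We have $\Delta H=\sigma H-\zeta\mu$ and $\Delta(\Gamma*\tilde\mu_\cS)=\sigma\Gamma*\tilde\mu_\cS-\tilde\mu_\cS$. Since the $\mu_T$ have disjoint supports, the two terms $\sum_T\int\mu_T^2$ cancel. What remains is $\HH(\cS)-C_0m(\cS)^2$. Taking $\cS'$ empty proves (i).

In general we obtain
$$2\tau\iint k(y-x)\,\tilde\mu_\cS(x)\,\tilde\mu_{\cS'}(y)\leq\HH(\cS)+\tau^2\HH(\cS')+\err,\qquad k=(\partial_e^2-\partial_{e^\perp}^2)\Gamma .$$
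If $z$ has length $t$ and makes an angle $\vartheta$ with $e$, then $k(z)=(\Gamma''(t)-\Gamma'(t)/t)\cos2\vartheta$. The first factor is $1/(\pi t^2)$ if $\sigma=0$ and $K_2(t)/(2\pi)$ if $\sigma=1$. So $k(a_{T'}-a_T)\geq c\ell^{-2}$.

Using \eqref{point} in each variable, we replace $\epsilon_T\mu_T$ by $2\pi|d(T)|\delta_{a_T}$. The error is at most $M^*\delta_T\ell^{-3}$, which is negligible under either assumption. This proves (ii).
\end{proof}

\begin{lemma}\label{lem-gap}
There is a universal $b\geq2$ such that two cells in $B_4$ of nonzero degree, lying in different groups, are at distance at least $2M^{-b}$.
\end{lemma}

\begin{proof}
The distance between the two cells is at least $s$. By Lemma \ref{lem-cl}, $\HH(\{T\})\leq M^*$ for each of them. Then \eqref{two} with $\tau=1$ gives $|a_T-a_{T'}|^{-2}\leq M^*$.
\end{proof}

We now define the {\it vortices} to be the groups $T_k\subset B_{7/2}$ of nonzero degree, and we write $a_k=a_{T_k}$ and $d_k=d(T_k)$. Each contains a cell of nonzero degree. By Lemma \ref{lem-gap}, every cell of nonzero degree outside $T_k$ is at distance at least $M^{-b}$ from $T_k$. In particular $|a_k-a_l|\geq M^{-b}$ for $k\neq l$. The points in Theorem \ref{thm-pair} are the $a_k$ that lie in $B_2$.

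\begin{proof}[Proof of Theorem \ref{thm-pair}]
The estimate \eqref{jac} follows from Lemma \ref{lem-cl}, by summing \eqref{point} over the groups.

{\it Proof of \eqref{deg}.} Consider the circles $\partial B(a_k,t)$ with $M^*s\leq t\leq M^{-b}/4$. Except for a set of $t$ of length $M^*r$, such a circle misses all cells, encloses $T_k$, and encloses no other cell of nonzero degree. On it we have $\rho\geq1/2$, and $u$ has degree $d_k$. Since $|\int_{B(a_k,t)}h|\leq CMt\leq1$, the circulation of $v$ has modulus at least $\pi|d_k|$. Hence
$$\int_{\partial B(a_k,t)}|\nabla_Au|^2\geq c\,d_k^2/t .$$
Integrating in $t$ gives at least $c\,d_k^2|\log\e|$. These annuli are disjoint, so \eqref{deg} holds, even for the sum over all vortices in $B_{7/2}$. In what follows we may assume that there is a vortex, and hence that $F\geq1$.

{\it Proof of \eqref{pair}.} For a group $T\subset B_4$ put
$$w_T=\sigma\int H\mu_T+C_0d(T)^2.$$
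By Lemma \ref{lem-two}(i), $w_T\geq\HH(\{T\})\geq\err$.

The circles concentric with $B_1$ that meet some group have radii in a set of length $M^*s$. So there is a radial Lipschitz function $0\leq\phi\leq1$ that is constant on each group, equals $1$ on $B_{5/2}$, vanishes outside $B_3$, and satisfies $|\nabla\phi|\leq C$. Therefore
\begin{equation}\label{sumw}
\sum_{a_k\in B_2}w_{T_k}^+\leq\sum_T\phi|_T\,w_T+\err\leq\sigma\int\phi H(-\Delta H+H)+C_0\sum_kd_k^2+\err\leq CF .
\end{equation}

Fix $\ell>0$ and tile the plane with squares of side $\ell/20$. For a square $Q$, let $\cS_Q$ be the family of vortices with $a_k\in Q\cap B_2$. Then
$$\HH(\cS_Q)\leq\sum_{T_k\in\cS_Q}w_{T_k}^++C_0m(\cS_Q)^2,\qquad\sum_Qm(\cS_Q)^2\leq P(\ell)+\sum_kd_k^2 .$$
Suppose that $a_k\in Q$, $a_l\in Q'$ and $\ell/2<|a_k-a_l|\leq\ell$. Then $\ell\geq M^{-b}$, and Lemma \ref{lem-two}(ii) applies to $\cS_Q$ and $\cS_{Q'}$, with $e$ the direction of $a_l-a_k$. Each square belongs to a bounded number of such pairs. Summing \eqref{two} with $\tau=1$ over these pairs, and using \eqref{deg} and \eqref{sumw}, we find
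$$P(\ell)-P(\ell/2)\leq C\ell^2\big(F+P(\ell)\big).$$
Apply this to $2^{-i}\ell$ for $i\geq0$ and sum. Since $P$ is nondecreasing and vanishes near $0$, we get $P(\ell)\leq C\ell^2(F+P(\ell))$. This proves \eqref{pair} for $\ell\leq\ell_0$, with $\ell_0=\ell_0(R)>0$.

Covering $B_2$ by boundedly many sets of diameter $\ell_0$ gives
$$\Big(\sum_{a_k\in B_2}|d_k|\Big)^2\leq C\Big(P(\ell_0)+\sum_k d_k^2\Big)\leq CF.$$
This proves \eqref{pair} for $\ell>\ell_0$.

{\it The case $\sigma=0$.} Here $\HH(\{T_k\})=C_0d_k^2$. If $|d_k|\leq|d_l|$, apply \eqref{two} to these two vortices with $\tau=|d_k|/|d_l|$. It gives $d_k^2|a_k-a_l|^{-2}\leq Cd_k^2$.
\end{proof}

We also record the conditions satisfied by a single vortex.

\begin{lemma}\label{lem-one}
Let $\sigma=1$ and $a_k\in B_2$, and put $H_k=H-\Gamma*\mu_{T_k}$. Then
$$\nabla H_k(a_k)=\err,\qquad\HH(\{T_k\})=2\pi d_kH_k(a_k)+C_0d_k^2+\err .$$
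In particular, $H_k(a_k)\leq C|d_k|$ if $d_k<0$.
\end{lemma}

\begin{proof}
Subtract from $H$ the functions $\Gamma*\mu_T$ for all cells $T\subset B_4$. The result solves $\Delta f=f$ in $B_3$ and has $H^1$ norm at most $M^*$.

Now let $T$ be one of these cells, not contained in $T_k$. If $d(T)\neq0$, it lies at distance at least $M^{-b}$ from $T_k$, so $\|\Gamma*\mu_T\|_{C^2(T_k)}\leq M^*$. If $d(T)=0$, then \eqref{point} bounds this norm by $M^*rs^{-3}$, which is negligible. Hence $\|H_k\|_{C^2(T_k)}\leq M^*$.

Since $\Gamma$ is even, $\int\nabla(\Gamma*\mu_{T_k})\,\mu_{T_k}=0$. The two identities now follow from \eqref{first}, the definition of $\HH$, and \eqref{point}. The last claim follows from Lemma \ref{lem-two}(i).
\end{proof}

\section{Mean-field limits}\label{sec-MF}

We take $\alpha=\alpha_0/2$ and write $N=N_\e$. From now on, $h$ and $\mu$ denote the limits in Theorem \ref{thm-MF}.

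\begin{proof}[Proof of Theorem \ref{thm-MF}]
Suppose first that the solutions are stable in a disc $B_8\subset\Omega$. By \eqref{hyp}, Theorem \ref{thm-pair} applies with $F\leq CN^2$. Along a further subsequence,
$$\frac{2\pi}N\sum_kd_k^{\pm}\delta_{a_k}\rightharpoonup\nu_\pm\quad\text{in }B_2,$$
where $d_k^\pm$ are the positive and negative parts of $d_k$. By \eqref{jac}, $\mu=\nu_+-\nu_-$ in $B_2$. Put $\nu=\nu_++\nu_-$.

{\it Step 1: $\nu\in L^2$.} The diagonal terms contribute $o(1)$ by \eqref{deg}, so \eqref{pair} gives
$$(\nu\otimes\nu)\big(\{|x-y|<\ell\}\big)\leq C\ell^2 .$$
Thus the averages of $\nu$ over discs of radius $\ell/2$ are bounded in $L^2$, uniformly in $\ell$. Hence $\nu\in L^2(B_2)$ and $h\in H^2_{\rm loc}(B_2)$.

{\it Step 2: Comparing $H_k$ with $h$.} For small $\eta>0$, let $\varrho_\eta$ be a standard radial mollifier supported in $B(0,\eta)$. Normalize it so that $f*\varrho_\eta=f$ whenever $\Delta f=f$; its mass then tends to $1$ as $\eta\to0$. The kernel $\Gamma_\eta=\Gamma-\Gamma*\varrho_\eta$ is smooth away from $0$ and vanishes outside $B(0,\eta)$. It satisfies
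$$|\Gamma_\eta(x)|\leq C\log\frac1{|x|},\qquad|\nabla\Gamma_\eta(x)|\leq \frac C{|x|}\quad\text{in }B(0,\eta),\qquad(-\Delta+1)\Gamma_\eta=\delta_0-\varrho_\eta .$$
Write $\mu_\e=\mu(u_\e,A_\e)$. Near a vortex $a_k\in B_1$ we have
$$H_k-H*\varrho_\eta=\Gamma_\eta*(\zeta\mu_\e-\mu_{T_k})-\Gamma*\varrho_\eta*\mu_{T_k}.$$

We evaluate the right side with \eqref{point}. A group other than $T_k$ that contains a cell of nonzero degree lies at distance at least $M^{-b}/2$ from $T_k$, and we apply \eqref{point} to the whole group. For the remaining groups we apply it cell by cell, as in Lemma \ref{lem-one}. For $i=0,1$, fixed $\eta$ and small $\e$, this gives
\begin{equation}\label{moll}
\big|\nabla^i(H_k-H*\varrho_\eta)(a_k)\big|\leq2\pi\sum_{l\neq k}|d_l|\,|\nabla^i\Gamma_\eta(a_k-a_l)|+C_\eta|d_k| .
\end{equation}
Summing \eqref{pair} over dyadic scales, we have
$$\sum_{0<|a_k-a_l|\leq\eta}\frac{|d_k||d_l|}{|a_k-a_l|}\leq C\eta N^2 .$$
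Also $\sum d_k^2=o(N^2)$, and $N^{-1}H*\varrho_\eta\to h*\varrho_\eta$ in $C^1(\overline{B_1})$. Therefore
$$\limsup_{\e\to0}\frac1N\sum_{a_k\in B_1}|d_k|\,\Big|\frac1N\nabla^iH_k(a_k)-\nabla^i(h*\varrho_\eta)(a_k)\Big|\leq C\eta .$$

{\it Step 3: The equation in $B_1$.} By Step 2 and Lemma \ref{lem-one},
$$\int_{B_1}|\nabla h*\varrho_\eta|\,d\nu\leq C\eta,\qquad\int_{B_1}(h*\varrho_\eta)^+\,d\nu_-\leq C\eta .$$
Since $\nu\in L^2$, we may let $\eta\to0$ and obtain
\begin{equation}\label{signs}
\nabla h=0\quad\nu\text{-a.e. in }B_1,\qquad h\leq0\quad\nu_-\text{-a.e. in }B_1 .
\end{equation}
So $\mu=0$ a.e. on $\{\nabla h\neq0\}$. On $\{\nabla h=0\}$ we have $\Delta h=0$ a.e., because $h\in H^2_{\rm loc}$, and there $\mu=h$. This is the equation \eqref{limit} in $B_1$.

{\it Step 4: Conclusion.} Let $I$ bound the Morse indices. A solution cannot be unstable in $I+1$ disjoint discs. By a diagonal argument, there are a subsequence and a set $Z$ of at most $I$ points such that every point of $\Omega\setminus Z$ is the center of a disc in which all but finitely many of the solutions are stable. Hence the equation holds in $\Omega\setminus Z$.

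Points have zero $H^1$ capacity, so the equation holds in $\Omega$. Weak convergence in $H^1$ gives the boundary condition, and elliptic regularity gives $h\in W^{2,p}(\Omega)$ for all $p<\infty$. Finally, $\Delta h=h\mathbf 1_{\{\nabla h\neq0\}}$. The maximum principle yields $0\leq h\leq\lambda$, and $h>0$ on $\overline\Omega$ if $\lambda>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-micro}]
Since $h>0$, \eqref{signs} gives $\nu_-=0$ in $B_1$. Thus $\nu=\mu$ there, which is the first assertion.

By \eqref{pair}, distinct vortices are at distance at least $c/N$. By \eqref{deg} and \eqref{pair}, for $a_k\in B_1$ and $t\leq R$,
$$\sum_{|a_l-a_k|\leq t}|d_l|\leq\Big(P(2t)+\sum_ld_l^2\Big)^{1/2}\leq CN\big(t+|\log\e|^{-1/2}\big).$$
Integrating against $dt/t$ from $c/N$ to $\eta$, we obtain
$$\sum_{0<|a_l-a_k|\leq\eta}|d_l|\log\frac1{|a_l-a_k|}\leq CN\Big(\eta\log\frac1\eta+\frac{\log N}{|\log\e|^{1/2}}\Big).$$
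Assume that $\log N=o(|\log\e|^{1/2})$. Use \eqref{moll} with $i=0$, and let $\e\to0$ and then $\eta\to0$. This gives
$$\max_{a_k\in B_1}\big|N^{-1}H_k(a_k)-h(a_k)\big|\to0 .$$
Since $\min h>0$ and $\max|d_k|=o(N)$, Lemma \ref{lem-one} shows that $d_k>0$ and $\HH(\{T_k\})\leq CNd_k$. Then \eqref{two} with $\tau=1$ gives
$$\frac{d_kd_l}{|a_k-a_l|^2}\leq CN(d_k+d_l).$$
Hence $|a_k-a_l|^2\geq c/N$, and $N$ is comparable to $\hex$.
\end{proof}

\section{The obstacle problem in convex domains}\label{sec-convex}

As noted in the introduction, uniqueness of the patch is due to Caffarelli and Salazar \cite{CaS}. We give a short proof of the statement that we need, using the rotating nodal sets of Cabr\'e and Chanillo \cite{CC}.

\begin{proof}[Proof of Theorem \ref{thm-convex}]
The case $h\equiv\lambda$ is clear. Otherwise, since $h$ is subharmonic, Hopf's lemma shows that $\nabla h$ is a positive multiple of $n$ on $\partial\Omega$. So $K=\{\nabla h=0\}$ is a compact subset of $\Omega$. We claim that $K$ is connected.

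For a unit vector $e$, let $w_e=\partial_eh$ and $P_e=\{x\in\overline\Omega:w_e(x)>0\}$. In $\Omega\setminus K$, the function $w_e$ is analytic and $\Delta w_e=w_e$. By the maximum principle, each component of $P_e$ meets $\partial\Omega$. By convexity, $P_e\cap\partial\Omega$ is an arc. So $P_e$ is connected. It follows that $\Omega\setminus K$ is connected, and that $w_e$ does not vanish on any open subset of it.

Next, let $O$ be the region bounded by a Jordan curve in $P_e\cap\Omega$. Since $P_{-e}$ is connected and meets $\partial\Omega$, we have $w_e\geq0$ in $O$. As $\Delta w_e=w_e$ wherever $w_e>0$, we get $-\partial_e\mu=\Delta w_e-w_e\geq0$ in $O$. But $\mu$ vanishes near $\partial O$, so $\mu=0$ in $O$. The strong maximum principle then gives $w_e>0$ in $O$. Thus no closed curve in $P_e$ winds around a point of $K$.

Suppose that $p,q$ lie in different components of $K$, and consider the multivalued function $\frac1{2\pi}\arg\frac{z-p}{z-q}$. Fix a continuous branch on $\partial\Omega$. By the previous paragraph, it extends from $P_e\cap\partial\Omega$ to a branch $\theta_e$ on $P_e$.

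Call $x\in\Omega\setminus K$ a {\it crossing} for $e$ if $w_e(x)=0$ and $\nabla w_e(x)\neq0$. Taking one-sided limits, set
$$n_e(x)=\theta_e(x)-\theta_{-e}(x)\in\mathbb Z.$$
Two crossings $x,x'$ lie on a Jordan curve made of one arc in $P_e$ and one in $P_{-e}$. The winding numbers of a Jordan curve about $p$ and $q$ differ by at most one, so $|n_e(x)-n_e(x')|\leq1$.

On the other hand, some Jordan curve in $\Omega\setminus K$ separates $p$ from $q$. We may take it to meet $\{w_e=0\}$ transversally, at finitely many crossings. The alternating sum of the values of $n_e$ at these crossings is $\pm1$. Hence $n_e$ takes nonzero values, and they all have the same sign $\iota(e)$.

Clearly $\iota(-e)=-\iota(e)$. However, $\iota$ is locally constant. To see this, take a crossing $x$ with $n_e(x)\neq0$, and a path that starts on $\partial\Omega$, runs through $P_e$, passes transversally through $x$, and returns to $\partial\Omega$ through $P_{-e}$. For $e'$ near $e$, this path meets $\{w_{e'}=0\}$ at a single crossing $x'$, and $n_{e'}(x')=n_e(x)$. This contradicts the connectedness of the circle, and proves the claim.

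The critical values of a $W^{2,p}$ function on a planar domain, with $p>2$, form a null set \cite{dP}. So the connected set $h(K)$ is a single point, and $K=\{h=m\}$. By \eqref{limit}, $\mu=m\mathbf 1_{\{h=m\}}$. For any admissible $f$,
$$\int_\Omega\big(\nabla h\cdot\nabla(f-h)+h(f-h)\big)=m\int_{\{h=m\}}(f-m)\geq0 .$$
This variational inequality characterizes the minimizer.
\end{proof}

\end{document}
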